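\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{assumps}[thm]{Assumptions}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\wF}{\widehat F}
\newcommand{\wO}{\widetilde{\mathcal O}}
\newcommand{\exc}{\operatorname{exc}}

\begin{document}

\title{Dehn fillings of punctured torus bundles and semi-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gordon's conjecture that the figure eight knot exterior is the only hyperbolic knot manifold having a toroidal filling slope and a Seifert filling slope at distance greater than $5$. Work of Boyer, Gordon and Zhang had left open the cases in which the toroidal slope bounds a genus one fibre or semi-fibre with three or more boundary components. We bound the distance to a small Seifert slope by $3$ for such semi-fibres and by $5$ for such fibres. The main step uses twisted Reidemeister torsion to determine the Seifert filling, and then shows that the monodromy cannot be pseudo-Anosov.
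\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a \emph{hyperbolic knot manifold}: a compact, connected, orientable $3$-manifold, bounded by one torus, whose interior carries a complete hyperbolic metric of finite volume. We write $M(\alpha)$ for its Dehn filling along a slope $\alpha$ and $\Delta(\alpha,\beta)$ for the distance between two slopes. This paper concerns the following part of Gordon's conjecture on exceptional fillings (\cite{Go2}; see \cite[Conjecture 1.1]{BGZ4}).

\begin{conj}[Gordon]\label{conj}
If $M(\alpha)$ is Seifert fibred, $M(\beta)$ is toroidal and $\Delta(\alpha,\beta)>5$, then $M$ is the exterior of the figure eight knot.
\end{conj}

The figure eight knot has toroidal slopes $0,\pm4$ and Seifert slopes $\infty,\pm1,\pm2,\pm3$, so it is a true exception. The number $5$ cannot be lowered, since it is attained on infinitely many manifolds \cite[Example 2.1]{BGZ4}. For arbitrary non-hyperbolic fillings, Lackenby and Meyerhoff \cite{LM} bounded the distance by $8$, and Agol \cite{Ag} showed that it exceeds $5$ for only finitely many $M$.

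Boyer, Gordon and Zhang reduced the conjecture to the case that $M(\alpha)$ is irreducible and \emph{small Seifert}, meaning that it has a base orbifold $S^2(a_1,a_2,a_3)$ with $a_i\ge1$. They then studied an essential $m$-punctured torus $F\subset M$ of slope $\beta$. They settled the case $m=1$ in \cite{BGZ3} and the case $m=2$ in \cite{BGZ4}. In \cite{BGZ2} they settled the case $m\ge3$, provided that $F$ is neither a \emph{fibre} of a bundle over the circle nor a \emph{semi-fibre}, that is, a surface splitting $M$ into two twisted $I$-bundles. The characteristic submanifold method of \cite{BGZ2} does not apply to fibres and semi-fibres, and the involutions used for $m\le2$ are not available for larger $m$. We treat these remaining cases and obtain the whole conjecture.

\begin{thm}\label{thm: conj}
Conjecture \ref{conj} is true. Thus if $M(\alpha)$ is Seifert fibred, $M(\beta)$ is toroidal and $\Delta(\alpha,\beta)>5$, then $M$ is the figure eight knot exterior and, up to symmetry, $(\alpha,\beta)$ is $(-2,4)$ or $(-3,4)$.
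\end{thm}

The new ingredient is the following theorem.

\begin{thm}\label{thm: precise}
Let $F$ be an $m$-punctured torus of slope $\beta$ in a hyperbolic knot manifold $M$, where $m\ge3$, and suppose that $M(\alpha)$ is an irreducible small Seifert manifold.

$(1)$ If $F$ is a semi-fibre, then $\Delta(\alpha,\beta)\le3$.

$(2)$ If $F$ is a fibre and the torus bundle $M(\beta)$ has Anosov monodromy, then $\Delta(\alpha,\beta)\le3$.

$(3)$ If $F$ is any fibre, then $\Delta(\alpha,\beta)\le5$.
\end{thm}

Theorem \ref{thm: conj} completes the list of manifolds on which a toroidal slope is far from another exceptional slope. Let $Wh$ be the Whitehead link exterior, with slopes as in \cite{BGZ4}.

\begin{cor}\label{cor: exceptional}
If $M(\beta)$ is toroidal, $M(\alpha)$ is not hyperbolic and $\Delta(\alpha,\beta)>5$, then $M$ is one of $Wh(1)$, $Wh(2)$, $Wh(-5)$, $Wh(-5/2)$.
\end{cor}

It also removes the hypothesis on punctured torus bundles from \cite[Theorem 1.8]{BGZ4}.

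\begin{cor}\label{cor: very small}
If $M(\beta)$ is toroidal and $M(\alpha)$ is a Seifert manifold whose fundamental group has no non-abelian free subgroup, then $\Delta(\alpha,\beta)\le5$.
\end{cor}

We do not claim that the bounds in Theorem \ref{thm: precise} are sharp, and we prove nothing about the distance between two atoroidal Seifert fillings.

Several ideas in the proof have antecedents. The dihedral quotient in \S\ref{sec: semi} is taken from \cite[\S7]{BGZ4}, where Heegaard genera of covers are also compared when $m=2$. Abelian torsion was used to restrict Seifert surgeries by Kadokami \cite{Ka}. The appeal to the degeneracy slope in \S\ref{sec: nonperiodic} is standard; compare \cite{Ni}. Proposition \ref{prop: sutured} is a version for several boundary tori of theorems of Gabai \cite{Ga} and Lackenby \cite{La}; see also \cite{BT}. The curvature count in \S\ref{sec: triangle} is of the kind used for one-relator products by Duncan and Howie \cite{DH}.

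In \S\ref{sec: reductions} we derive the other results from Theorem \ref{thm: precise} and fix notation. Semi-fibres are dealt with in \S\ref{sec: semi}. For fibres, \S\ref{sec: torsion} establishes a torsion identity, and \S\ref{sec: nonperiodic} uses it to reduce to the case that the monodromy of $M(\beta)$ has order $k\in\{3,4,6\}$. In \S\ref{sec: periodic} we show that the Seifert invariants of $M(\alpha)$ are then congruent to those of $M(\beta)$. If $k$ divides $m\Delta(\alpha,\beta)$, the proof is finished in \S\ref{sec: divides} by a Thurston norm argument. Otherwise it is finished in \S\ref{sec: last}, using a rigidity property of homomorphisms to triangle groups which is proved in \S\ref{sec: triangle}.

\section{Initial assumptions and reductions}\label{sec: reductions}

\begin{proof}[Proof of Theorem \ref{thm: conj}, given Theorem \ref{thm: precise}]
By \cite[Theorem 1.2 and Proposition 3.3]{BGZ3}, $M(\alpha)$ is an irreducible small Seifert manifold. Choose an essential $m$-punctured torus $F$ of slope $\beta$ as in \cite[\S2]{BGZ2}. The distance is at most $5$ if $m=1$ \cite[Theorem 1.3]{BGZ3}, and also if $m\ge3$ and $F$ is neither a fibre nor a semi-fibre \cite[Theorem 2.7]{BGZ2}. Theorem \ref{thm: precise} excludes the other cases with $m\ge3$. So $m=2$, and $M$ is the figure eight knot exterior by \cite[Theorem 1.2]{BGZ4}. The slopes are read off from the list in the introduction.
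\end{proof}

\begin{proof}[Proof of the corollaries]
By geometrisation, a non-hyperbolic filling is reducible, toroidal or Seifert fibred. A reducible slope has distance at most $3$ from a toroidal one \cite{Oh,Wu}, and two toroidal slopes at distance greater than $5$ occur only on the four manifolds listed \cite{Go1}. Since $Wh(1)$ is the figure eight knot exterior, Corollary \ref{cor: exceptional} follows. The $\pm2$ and $\pm3$ surgeries on the figure eight knot have hyperbolic base orbifolds, which gives Corollary \ref{cor: very small}.
\end{proof}

It remains to prove Theorem \ref{thm: precise}.

\begin{assumps}
The $m$-punctured torus $F$ is a fibre or semi-fibre of $M$ of slope $\beta$, with $m\ge3$. The filling $M(\alpha)$ is irreducible and has base orbifold $S^2(a_1,a_2,a_3)$. We put
\[
n=\Delta(\alpha,\beta)\ge2,\qquad N=nm,\qquad G=\pi_1(M(\alpha)).
\]
\end{assumps}

There is a presentation
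\begin{equation}\label{eq: presentation}
G=\langle f_1,f_2,f_3,h : f_i^{a_i}=h,\ f_1^{c_1}f_2^{c_2}f_3^{c_3}=1\rangle,\qquad \gcd(a_i,c_i)=1,
\end{equation}
in which $h$ is the regular fibre and $f_i$ is the fibre over the $i$th cone point. The orbifold group is
\[
\Gamma=G/\langle h\rangle=\langle x_1,x_2,x_3: x_i^{a_i}=x_1x_2x_3=1\rangle,
\]
where $x_i$ is the image of $f_i^{c_i}$. If $G$ is cyclic, then $M(\alpha)$ has a Heegaard torus, and we choose the Seifert structure so that $h$ generates $G$. Otherwise every $a_i$ is at least $2$.

Let $H$ be the image of $\pi_1(F)$ in $G$. It is a normal subgroup generated by $m+1$ elements. We shall compare this with the following lower bound.

\begin{lemma}\label{lem: rank}
Suppose that an epimorphism from $G$ to a finite group $Q$ kills $h$ and sends $x_i$ to an element of order $o<a_i$. Then its kernel needs at least $|Q|/o-1$ generators.
\end{lemma}

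\begin{proof}
The kernel maps onto the group of a closed orientable $2$-orbifold with at least $|Q|/o$ cone points of order $b=a_i/o\ge2$. Hence it maps onto $(\Z/b)^{|Q|/o-1}$.
\end{proof}

\section{The proof of Theorem \ref{thm: precise} when $F$ is a semi-fibre}\label{sec: semi}

\begin{prop}
If $F$ is a semi-fibre, then $n\le3$. If moreover $M(\alpha)$ is not a prism manifold, then $n\le2+4/m$.
\end{prop}

\begin{proof}
Here $m$ is even, so $m\ge4$. The group $\pi_1(M)/\pi_1(F)$ is infinite dihedral. The slope $\beta$ dies in it. A slope dual to $\beta$ crosses $F$ exactly $m$ times, so it maps to the $(m/2)$th power of a generating translation. Therefore $G/H$ is dihedral of order $N\ge8$.

Some $f_i$ maps to a reflection. Its power $h$ is central, so $h$ maps to the identity. The images of $x_1,x_2,x_3$ generate $G/H$ and have trivial product, so exactly two of them are reflections, say those of $x_1$ and $x_2$. Thus $a_1$ and $a_2$ are even.

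If one of them exceeds $2$, Lemma \ref{lem: rank} gives $N/2-1\le m+1$, that is, $n\le2+4/m\le3$. If $a_1=a_2=2$, then $M(\alpha)$ is a prism manifold. In that case $n\le3$ by \cite[Proposition 7.2(5)]{BGZ4}, which is proved there for every $m$.
\end{proof}

\section{Reidemeister torsion}\label{sec: torsion}

From now on $F$ is a fibre. Its monodromy $\varphi$ is pseudo-Anosov and permutes the boundary components cyclically. Let $\wF$ be the capped-off torus, let $A\in SL_2(\Z)$ be the action of $\varphi$ on $H_1(\wF)$, and let $T$ be the trace of $A$.

The fibration gives an epimorphism $u:\pi_1(M)\to\Z$ which kills $\beta$ and sends a dual slope to $\pm m$. It induces $\bar u:G\to\Z/N$, with kernel $H$. Let $K\in G$ be the class of the core of the filling solid torus, and put
\[
d=\bar u(h),\qquad d_i=\bar u(f_i).
\]

For an irreducible representation $\psi:G\to GL_s(\C)$, let $\varphi_i$ be the automorphism of $H_i(F;\psi)$ induced by the monodromy, and set
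\[
\tau_\psi(t)=\frac{\det(1-t\varphi_1)}{\det(1-t\varphi_0)}.
\]
If $\zeta^N=1$, then $\tau_{\psi\otimes\zeta^{\bar u}}(1)=\tau_\psi(\zeta)$. For the trivial representation,
\begin{equation}\label{eq: alexander}
\tau_1(t)=\frac{(1-Tt+t^2)(1-t^m)}{(1-t)^2}.
\end{equation}
If $\psi$ is non-trivial on the normal subgroup $H$, then $H_0(F;\psi)=0$. In that case $\tau_\psi$ is a polynomial of degree $sm$ with constant term $1$.

\begin{prop}\label{prop: torsion}
There are $g_0\in G$ and $\epsilon=\pm1$ such that every non-trivial irreducible $\psi:G\to GL_s(\C)$ satisfies
\[
\tau_\psi(1)\prod_{i=1}^3\det(1-\psi(f_i))=\epsilon^s\det\psi(g_0)\,\det(1-\psi(K))\det(1-\psi(h)).
\]
\end{prop}

\begin{proof}
Since $H_0(M;\psi)=0$, the denominator of $\tau_\psi(1)$ is non-zero. By the Wang sequence, $M$ is $\psi$-acyclic exactly when $\tau_\psi(1)\ne0$, and this number is then its torsion \cite{Mi}. Note that $\psi(h)$ is a scalar. We decompose $M(\alpha)$ in two ways: as $M$ together with a solid torus, and as $S\times S^1$ together with three solid tori, where $S$ is a pair of pants.

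Suppose first that the right-hand side is non-zero. As $f_i^{a_i}=h$, no $\psi(f_i)$ has eigenvalue $1$. So all the splitting tori, and all the pieces other than $M$, are acyclic. Hence $M(\alpha)$ and $M$ are acyclic too. The tori have torsion $1$, a solid torus with core $g$ has torsion $\det(1-\psi(g))^{-1}$, and $S\times S^1$ has torsion $\det(1-\psi(h))$. The formula now follows from the multiplicativity and topological invariance of torsion \cite{Tu}. The factor $\epsilon^s\det\psi(g_0)$ records the ordering, orientation and lifting of cells. These choices are made once for all $\psi$, so $g_0$ and $\epsilon$ do not depend on $\psi$.

It remains to show that the left-hand side vanishes when the right-hand side does. If $\psi(K)$ has eigenvalue $1$, then $H_2(\partial M;\psi)\cong H^0(\partial M;\psi)\ne0$, whereas $H_3(M,\partial M;\psi)\cong H^0(M;\psi)=0$. So $H_2(M;\psi)\ne0$ and $\tau_\psi(1)=0$. Suppose finally that $\psi(h)=1$ and that none of $\psi(K),\psi(f_1),\psi(f_2),\psi(f_3)$ has eigenvalue $1$. Then
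\[
H_*(M;\psi)\cong H_*(M(\alpha);\psi)\cong H_*(S;\psi)\otimes H_*(S^1),
\]
which is non-zero because $\chi(S)\ne0$. Again $\tau_\psi(1)=0$.
\end{proof}

In particular, for each $N$th root of unity $\zeta\ne1$,
\begin{equation}\label{eq: abelian}
\tau_1(\zeta)\prod_{i=1}^3(1-\zeta^{d_i})=\epsilon\,\zeta^{\bar u(g_0)}(1-\zeta^{\bar u(K)})(1-\zeta^d).
\end{equation}

\begin{lemma}\label{lem: gcd}
We have $\gcd(d,N)<3m$. Hence $d\ne0$ in $\Z/N$ if $n\ge3$, and $2d\ne0$ if $n\ge6$.
\end{lemma}

\begin{proof}
Suppose that $N'=\gcd(d,N)\ge3m$. Then $h$ does not generate $G$, so every $a_i\ge2$. Let $\zeta$ be a primitive $N'$th root of unity. Since $N'>m$ and $N'\ge9$, formula \eqref{eq: alexander} shows that $\tau_1(\zeta)\ne0$. By \eqref{eq: abelian}, some $d_i$ is divisible by $N'$. Lemma \ref{lem: rank} shows that the kernel of $G\to\Z/N'$ needs $N'-1$ generators. But it is generated by $H$ and one more element. So $3m-1\le m+2$, which is false.
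\end{proof}

\section{The proof of Theorem \ref{thm: precise} when $F$ is a fibre and $|T|\ge2$}\label{sec: nonperiodic}

\begin{prop}\label{prop: anosov}
If $|T|\ge3$, then $n\le3$.
\end{prop}

\begin{proof}
Suppose that $n\ge4$, and let $P=I+A^m+\dots+A^{(n-1)m}$. In $\pi_1(M(\beta))=\Z^2\rtimes_A\Z$ a slope dual to $\beta$ has the form $(v,m)$, so $\alpha^{\pm1}=(Pv,N)$. Since $A^N-I=P(A^m-I)$, we obtain an epimorphism
\[
G\to(\Z^2/P\Z^2)\rtimes\Z/N
\]
lifting $\bar u$. The image of $h$ is central. So $A^{d_0}$ acts trivially on $\Z^2/P\Z^2$, where $d_0=\gcd(d,N)$, and $d_0\le N/2$ by Lemma \ref{lem: gcd}. Thus $(A^{d_0}-I)\Z^2\subset P\Z^2$, and
\[
|\det(A^N-I)|\le|\det(A^m-I)|\,|\det(A^{d_0}-I)|.
\]
Let $\Lambda\ge(3+\sqrt5)/2$ be the spectral radius of $A$. For $i\ge1$, the number $|\det(A^i-I)|$ lies between $\Lambda^i(1-\Lambda^{-i})^2$ and $\Lambda^i(1+\Lambda^{-i})^2$. Therefore $\frac12\Lambda^N\le4\Lambda^{m+d_0}$. This is impossible, because $N-m-d_0\ge m\ge3$ and $\Lambda^3>8$.
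\end{proof}

This proves Theorem \ref{thm: precise}(2). \emph{For the rest of the proof of Theorem \ref{thm: precise} we assume that $|T|\le2$ and $n\ge6$, and seek a contradiction.} In particular $N\ge18$.

\begin{lemma}\label{lem: prong}
There is a slope $\delta$ at distance $1$ from both $\alpha$ and $\beta$. Consequently we may take $K=\delta$, and then $\bar u(K)=m$ and $\beta=K^{\pm n}$ in $G$.
\end{lemma}

\begin{proof}
The invariant foliations of $\varphi$ have the same number of prongs at every puncture. If this number were at least $2$, the Euler--Poincar\'e formula would show that they have no singularities on $\wF$. Then $A$ would be Anosov. So each puncture has one prong, and $\varphi$ has an interior singularity with at least three prongs. The degeneracy locus of the suspension flow is therefore a single curve $\delta$, with $\Delta(\delta,\beta)=1$.

If $\Delta(\alpha,\delta)\ge2$, Fried's surgery \cite{Fr} gives a pseudo-Anosov flow on $M(\alpha)$ with a singular orbit. But a pseudo-Anosov flow on a closed Seifert manifold is, up to finite covers, equivalent to a geodesic flow \cite[Theorem A]{BF}, and so has no singular orbit. Hence $\Delta(\alpha,\delta)\le1$. Finally $\alpha\ne\delta$ because $n>1$.
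\end{proof}

\begin{prop}\label{prop: parabolic}
$T\ne\pm2$.
\end{prop}

\begin{proof}
If $T=2$, then $b_1(M)\ge2$. Any two non-hyperbolic filling slopes on such a manifold are at distance at most $5$ \cite{BGZ1}.

Suppose that $T=-2$, and put $\theta=\pi/N$. Take absolute values in \eqref{eq: abelian} at $\zeta=e^{2i\theta}$ and at $\zeta=e^{4i\theta}$. No factor vanishes, by Lemma \ref{lem: gcd}. The first equation, and the quotient of the second by the first, are
\[
4\cos^2\theta\prod_i|\sin d_i\theta|=\sin^2\theta\,|\sin d\theta|,\qquad
|\cos d\theta|=(1-\tan^2\theta)^2\prod_i|\cos d_i\theta|.
\]
Let $s=\max_i|\sin d_i\theta|$. Each $|\sin d_i\theta|$ is at least $\sin\theta$, and $\theta\le\pi/18$. So the first equation gives $|\sin d\theta|\ge3s$. The square of the second gives $\sin^2d\theta\le3s^2+4\tan^2\theta\le8s^2$, a contradiction.
\end{proof}

\section{The Seifert invariants when $|T|\le1$}\label{sec: periodic}

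Now $A$ has order $k=3,4$ or $6$, according as $T=-1,0$ or $1$. Let $(p_1,p_2,p_3)$ be an ordering of $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$ respectively, and put $e_i=k/p_i$. Then $e_1+e_2+e_3=k$ and
\begin{equation}\label{eq: flat}
\tau_1(t)=\frac{(1-t^k)(1-t^m)}{(1-t^{e_1})(1-t^{e_2})(1-t^{e_3})}.
\end{equation}

\begin{lemma}\label{lem: invariants}
The $p_i$ can be ordered so that $d=\pm k$ and $d_i=\pm e_i$ in $\Z/N$.
\end{lemma}

\begin{proof}
Put $\theta=\pi/N$, $(y_0,\dots,y_3)=(k,d_1,d_2,d_3)$ and $(z_0,\dots,z_3)=(d,e_1,e_2,e_3)$, using any integer representatives. For $b=1,2,3,4$ the root $\zeta=e^{2ib\theta}$ has $\zeta^m\ne1$. By \eqref{eq: abelian} and \eqref{eq: flat},
\[
\prod_j\sin(b\theta y_j)=\epsilon\,\eta^b\prod_j\sin(b\theta z_j),
\]
where $\eta$ is a root of unity independent of $b$. For $b=1,2$ both sides are non-zero, by Lemma \ref{lem: gcd}. In particular $\eta=\pm1$, and no $\cos\theta y_j$ or $\cos\theta z_j$ vanishes.

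Write $Y_j=\sin^2\theta y_j$ and $Z_j=\sin^2\theta z_j$. The equation for $b=1$ gives $\prod Y_j=\prod Z_j$. Dividing the other three equations by it gives
\begin{gather*}
\prod\cos\theta y_j=\eta\prod\cos\theta z_j,\qquad \prod(3-4Y_j)=\prod(3-4Z_j),\\
\prod(1-2Y_j)\cos\theta y_j=\eta\prod(1-2Z_j)\cos\theta z_j.
\end{gather*}
So the monic quartics $\prod(X-Y_j)$ and $\prod(X-Z_j)$ agree at $X=0,1,\frac34,\frac12$, and are equal. Thus the $y_j$ and the $z_j$ coincide up to order and sign modulo $N$. Since $N\ge18$, we have $k\not\equiv\pm e_i$. The lemma follows.
\end{proof}

\section{The case that $|T|\le1$ and $k$ divides $N$}\label{sec: divides}

We write $\|\cdot\|$ for the Thurston norm \cite{Th}.

\begin{prop}\label{prop: sutured}
Let $X$ be a compact orientable $3$-manifold with hyperbolic interior of finite volume and boundary tori $P_1,\dots,P_c$. Let $\xi\in H_2(X)$ have non-zero image in $H_2(X,\partial X)$. There are slopes $s_i$ on $P_i$ with the following properties.

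$(1)$ If $\gamma_i\ne s_i$ for every $i$, then $\xi$ has non-zero norm in $X(\gamma_1,\dots,\gamma_c)$.

$(2)$ Every $z\in H_2(X,\partial X;\mathbb R)$ satisfies $\sum_i|\partial_iz\cdot s_i|\le\|z\|$, where $\partial_iz\in H_1(P_i;\mathbb R)$ is the boundary of $z$ on $P_i$.
\end{prop}

\begin{proof}
Regard $X$ as a taut sutured manifold with toral sutures $\partial X$. For each vertex of the unit ball of the norm, choose a norm-minimizing surface representing a multiple of it. By convexity, it is enough to prove (2) for the classes of these finitely many surfaces $Q$.

We use Scharlemann's hierarchy theorem \cite[Theorems 4.19 and 7.8]{Sc}, with finitely many parametrizing surfaces treated at once as in \cite[Theorem 7.1]{Ta}. It gives a sequence of taut decompositions from $X$ to a sutured manifold $X'$ such that:
\begin{itemize}
\item the decomposing surfaces miss $\partial X$, and the first represents $\pm\xi$;
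\item each is a product disk, a non-trivial product annulus, or a conditioned surface with no separating closed component;
\item $H_2(X',\partial X'-\partial X)=0$;
\item each $Q$ gives a parametrizing surface $Q'\subset X'$, with the same boundary on $\partial X$, such that $I(Q')\le I(Q)=2\|[Q]\|$.
\end{itemize}
Here the index $I$ of a surface is the number of times its boundary crosses the annular sutures, minus twice its Euler characteristic. It is non-negative on each component of a parametrizing surface.

By duality $H^1(X',\partial X)=0$. So the components of $X'$ which miss $\partial X$ are balls. The component $W_i$ containing $P_i$ contains no other $P_j$, and has $b_1(W_i)\le2$. Hence the rest of its boundary is a single torus $P_i'$. If $W_i$ were not a collar of $P_i$, then by hyperbolicity the other side of $P_i'$ would be a collar, a solid torus or a knot exterior. This would give $H^1(X,W_i)=0$, and so $H^1(X,P_i)=0$, contrary to the existence of $\xi$. Thus $W_i\cong P_i\times I$.

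The torus $P_i'$ carries sutures. Indeed, no collection of boundary circles of a conditioned surface bounds in $R_\pm$. So a closed component of $R_\pm$ can only arise as a copy of a closed component of a decomposing surface, and these do not separate. By tautness, the sutures on $P_i'$ are at least two parallel essential curves. Let $s_i$ be their slope.

If $\gamma_i\ne s_i$, filling $W_i$ along $\gamma_i$ gives a taut sutured solid torus. Tautness passes back up the sequence (\cite[Lemma 0.4]{Ga}, \cite[Theorem 3.6]{Sc}). So the first decomposing surface is norm-minimizing in $X(\gamma_1,\dots,\gamma_c)$. It has negative Euler characteristic, and (1) follows.

For (2), discard the disk components of $Q'\cap W_i$, whose boundaries are inessential. What remains has no component of positive Euler characteristic, and its boundary on $P_i'$ is homologous to $\pm\partial_i[Q]$. Its index is therefore at least $2|\partial_i[Q]\cdot s_i|$. Summing over $i$ gives (2).
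\end{proof}

\begin{prop}\label{prop: divides}
$k$ does not divide $N$.
\end{prop}

\begin{proof}
Suppose that it does. Let $X$ be the mapping torus of $\varphi^k$, a $k$-fold cyclic cover of $M$. It has $c=\gcd(k,m)$ boundary tori $P_i$, and $F$ has $m/c$ boundary components on each. Both $\alpha$ and $\beta$ lift to slopes $\alpha_i,\beta_i$ on $P_i$, and $\Delta(\alpha_i,\beta_i)=nc/k$.

Filling along all the $\beta_i$ gives the $3$-torus $X_\beta$. Filling along all the $\alpha_i$ gives a $k$-fold cover $X_\alpha$ of $M(\alpha)$. As $T\ne2$, we have $b_1(M(\alpha))=0$, so $M(\alpha)$ and $X_\alpha$ have non-zero Euler number. Hence $H_2(X_\alpha)$ is rationally generated by vertical tori. Thus the Thurston norm vanishes on both $X_\alpha$ and $X_\beta$.

We claim that some non-zero class in $H^1(X)$ vanishes on $\partial X$. Consider the $e^{2\pi i/k}$-eigenspace of the deck group in $H^1(X;\C)$. It contains a non-zero class coming from $X_\beta$. By Lemma \ref{lem: invariants}, the base orbifold of $X_\alpha$ has underlying surface a torus, on which the deck group acts by rotations of order dividing $k$ and does so faithfully. So the eigenspace also contains a non-zero class coming from $X_\alpha$. The first class vanishes on the $\beta_i$ and the second on the $\alpha_i$. If both were non-zero on $\partial X$, their restrictions would be linearly independent. But the corresponding eigenspace of $H^1(\partial X;\C)$ has dimension at most $2$, and by duality the image of restriction is half of it. This proves the claim.

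Apply Proposition \ref{prop: sutured} to a dual class $\xi\in H_2(X)$. By part (1), some $s_j$ is $\alpha_j$ and some $s_i$ is $\beta_i$. Hence $c\ge2$. Put $L(z)=\sum_i|\partial_iz\cdot s_i|$. By part (2),
\[
m=\|[F]\|\ge L([F])\ge\frac mc\cdot\frac{nc}k\ge m,
\]
since $n\ge6\ge k$. So equality holds throughout, and $s_i=\beta_i$ for all $i\ne j$.

The norm is linear near the fibred class $[F]$. The function $L$ is convex, is bounded above by the norm, and equals it at $[F]$. So $L$ equals the norm near $[F]$, and each summand of $L$ is linear there. For $i\ne j$, the summand $|\partial_iz\cdot\beta_i|$ vanishes at $[F]$, and hence vanishes identically. Applying deck transformations, we see that $\partial_iz$ is a multiple of $\beta_i$ for all $i$ and $z$.

The image of $H_2(X,\partial X;\mathbb R)$ in $H_1(\partial X;\mathbb R)$ has dimension $c$. So there is a class $z$ with $\partial z=\beta_j$. Let $z'$ be a deck translate of $z$ with $\partial z'=\beta_i$, where $i\ne j$. For small $t>0$, the classes $[F]+tz$ and $[F]+tz'$ have the same norm, whereas
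\[
L([F]+tz)\ne L([F])=L([F]+tz').
\]
This is a contradiction.
\end{proof}

\section{Homomorphisms from punctured tori to triangle groups}\label{sec: triangle}

This section is independent of the preceding ones. Let $(p,p_2,p_3)$ be an ordering of $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$ with $p_2\le p_3$. Let $k$ be its largest entry and $e=k/p$. Note that $k=\operatorname{lcm}(p_2,p_3)$. Fix $\sigma=\pm1$ and positive integers $l,j$ such that
\begin{equation}\label{eq: hyp}
m=el\ge3,\qquad j\ge6,\qquad j>k,\qquad p\nmid lj\ \text{ if }\ j\le2k.
\end{equation}
Put $a=lj+\sigma p$. If $e=1$ then $l\ge3$, and if $l=1$ then $(p,k,m)=(2,6,3)$. It follows that $a>2p$. Let
\[
\Pi=\langle y,z:y^{p_2}=z^{p_3}=1\rangle,\qquad x=yz,\qquad \Gamma=\Pi/\langle\!\langle x^a\rangle\!\rangle .
\]

\begin{prop}\label{prop: rigid}
Let $F$ be an oriented $m$-punctured torus, and let $\rho:\pi_1(F)\to\Gamma$ send every oriented boundary component to a conjugate of $x^j$. Then there is no pseudo-Anosov homeomorphism $\varphi$ of $F$ for which $\rho\circ\varphi_*$ is conjugate to $\rho$.
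\end{prop}

We first show that the punctures gather into $e$ disks, outside which $\rho$ comes from a covering of a Euclidean orbifold. We then show that $\varphi$ cannot move arcs far from these disks.

\subsection{Diagrams}
View $F$ as a torus $\wF$ with $m$ punctures. Orient it so that a small anticlockwise loop about each puncture maps to a conjugate of $x^{-\sigma j}$. Join the presentation complexes of $\langle y:y^{p_2}\rangle$ and $\langle z:z^{p_3}\rangle$ by an interval with midpoint $*$, obtaining a complex $B$ with $\pi_1(B,*)=\Pi$. Attaching a $2$-cell along $x^a$ gives a complex with fundamental group $\Gamma$.

A \emph{diagram} consists of disjoint disks $D_v\subset\wF$, whose interiors contain all the punctures, and a map of $F$ to this complex which induces $\rho$ and has the following properties.
\begin{itemize}
\item It sends $\Sigma=\wF-\bigcup\operatorname{int}D_v$ into $B$.
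\item It sends $\partial D_v$ to the loop $x^{w_v}$, for some $w_v\in\Z$.
\item On $D_v\cap F$ it factors through the presentation complex of $\langle x:x^a\rangle$.
\end{itemize}
Diagrams exist by transversality. Choose one with as few disks as possible, and let $\nu_v$ be the number of punctures in $D_v$. Then
\begin{equation}\label{eq: congruences}
w_v\equiv-\sigma j\nu_v\pmod a,\qquad \sum_vw_v\equiv0\pmod k.
\end{equation}
The second congruence holds because $\partial\Sigma$ is null-homologous and $x$ has order $k$ in $H_1(\Pi)$. By minimality, no disk has $\nu_v=w_v=0$.

\begin{lemma}\label{lem: types}
Each disk is of one of the following types:
\[
{\rm(A)}\ \ \nu=l,\ w=p;\qquad {\rm(B)}\ \ |w|>p;\qquad {\rm(C)}\ \ 0<|w|<p,\ \nu\ge m-1.
\]
If $l\ge2$, a disk of type {\rm(C)} has $\sigma=-1$, $\nu=m-1$ and $w=k-j$.
\end{lemma}

\begin{proof}
Suppose first that $l=1$. Then $w\equiv2\nu\pmod a$ and $\nu\le3$. Assume that $|w|\le2$. If $w=2\nu$, the type is (A). Otherwise $a=2\nu-w$, and this number lies between $5$ and $8$. Then $j\le10$, so $j$ and $a$ are odd by \eqref{eq: hyp}. Hence $|w|=1$ and $\nu\ge2$.

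Now let $l\ge2$. For some integer $\lambda$,
\[
w=\sigma(\lambda a-j\nu)=\lambda p+\sigma jr,\qquad\text{where } r=\lambda l-\nu.
\]
If $\lambda\le0$, then $|w|\ge\min(a,j)>p$. If $\lambda>e$, then
\[
|w|\ge(e+1)a-jm\ge a-k>(l-1)k-p\ge p.
\]
So suppose that $1\le\lambda\le e$. If $r=0$, the type is (A) or (B). If $r\ne0$, then $j>k$ gives $|w|>p$ unless $\lambda=e$ and $\sigma r=-1$. In that case $r=m-\nu\ge0$, so $r=1$, $\sigma=-1$ and $w=k-j<0$. Finally $j-k\ne p$ by \eqref{eq: hyp}.
\end{proof}

\begin{lemma}\label{lem: standard}
There are exactly $e$ disks, all of type {\rm(A)}. There is an orbifold covering $\wF\to S^2(p,p_2,p_3)$ for which the centres of the disks form the preimage of the first cone point $o$, and $\rho|\pi_1(\Sigma)$ is the composition
\[
\pi_1(\Sigma)\to\pi_1(S^2(p,p_2,p_3)-o)=\Pi\to\Gamma.
\]
\end{lemma}

\begin{proof}
Make the map on $\Sigma$ transverse to $*$. The arcs in the preimage of $*$ are the edges of a graph with vertices $D_v$. The vertex $D_v$ has $2|w_v|>0$ corners, labelled alternately $y$ and $z$ if $w_v>0$, and $y^{-1}$ and $z^{-1}$ if $w_v<0$.

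Suppose that an edge joins vertices with $w_v>0>w_{v'}$. Read anticlockwise from its ends, the two boundary words are $(yz)^{w_v}$ and $(yz)^{w_{v'}}$, or else $(zy)^{w_v}$ and $(zy)^{w_{v'}}$. So the two disks and a neighbourhood of the edge can be merged into one disk of a diagram. By minimality, every edge therefore joins vertices of the same sign. In particular, all corners along one boundary circle of a face have the same label.

Give the corners labelled $y^{\pm1}$ weight $1/p_2$ and the others weight $1/p_3$. For a face $f$, let $\exc(f)$ be the total weight of its corners minus $\chi(f)$. The boundary word of a disk face is trivial in $\Pi$. So its weight is a positive integer, and $\exc(f)\ge0$. Any other face has $\exc(f)>0$. There are $\sum|w_v|$ edges and $1/p_2+1/p_3=1-1/p$, so Euler's formula on the torus gives
\begin{equation}\label{eq: euler}
\sum_v\Bigl(1-\frac{|w_v|}p\Bigr)=\sum_f\exc(f)\ge0.
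\end{equation}

Suppose that a vertex $v_0$ has type (C). It is the only one, since $2(m-1)>m$. By \eqref{eq: euler}, any other vertex has $p\le|w|<2p<a$, and so contains a puncture. Thus there is at most one other vertex $v_1$. If $l=1$, then $0<|\sum w_v|\le4$, contrary to \eqref{eq: congruences}.

So $l\ge2$, $\sigma=-1$, $w_{v_0}=k-j$, and $v_1$ has one puncture. As $0<j<a$, the exponent $w_{v_1}$ is $j$ or $j-a$. Since $j<k+p$, \eqref{eq: hyp} shows that $p\nmid a$. So \eqref{eq: congruences} forces $w_{v_1}=j$, and the sum in \eqref{eq: euler} is $2-(2j-k)/p$. This is negative if $e\ge2$. Hence $k=p$ and the sum is $3-2j/p$.

The two vertices have opposite signs, so some face is not a disk, and the sum is positive. Since $j\ge6$, this forces $(p,p_2,p_3)=(6,2,3)$. A face other than a disk is an annulus with at least two corners or has $\chi<0$, so its excess is at least $2/3$. Therefore $j=7$, the sum is exactly $2/3$, and $w_{v_0}=-1$. Now $v_0$ carries a single loop edge, and its corner $y^{-1}$ is the only corner on a boundary circle of some face. That face is not a disk, so its excess is at least $1/2+1/3$. This is a contradiction.

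Thus no vertex has type (C). By \eqref{eq: euler}, every vertex has type (A), and every face is a disk with exactly $p_2$ corners $y$ or exactly $p_3$ corners $z$. The graph is then the pull-back, under an orbifold covering, of the graph in $S^2(p,p_2,p_3)$ with one vertex at $o$ and one loop separating the other two cone points. The labels determine $\rho$ on $\pi_1(\Sigma)$, and the lemma follows.
\end{proof}

\subsection{The proof of Proposition \ref{prop: rigid}}
Give $S^2(p,p_2,p_3)$ its Euclidean metric. By Lemma \ref{lem: standard}, $\wF$ becomes a flat torus, with $e$ \emph{marked points} at the centres of the disks. Put the same metric on $S^2(a,p_2,p_3)$, and let $\wO$ be its universal orbifold cover. This is a plane on which $\Gamma$ acts by isometries. It is flat except at the points over $o$, which we call \emph{poles}. The element $x$ rotates about a pole through the angle $2\pi/p$. The cone angle at a pole is
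\[
\Theta=\frac{2\pi a}p=lJ+2\pi\sigma>4\pi,\qquad\text{where } J=\frac{2\pi j}p>2\pi.
\]
So $\wO$ is CAT(0). A piecewise straight path with corners at poles is a geodesic if both angles at every corner are at least $\pi$.

Each peripheral subgroup of $\pi_1(F)$ fixes a unique pole. An essential embedded arc $\gamma$ joining punctures therefore determines a pair of poles, up to the action of $\Gamma$. Let $\ell(\gamma)$ be the distance between them. Suppose that $\varphi$ is pseudo-Anosov and that $\rho\circ\varphi_*$ is conjugate to $\rho$. Then $\ell(\varphi^i\gamma)=\ell(\gamma)$ for all $i$. Fix a simple closed geodesic $C$ of the flat torus which misses the marked points; we may assume that it misses the disks. The geometric intersection number of $\varphi^i\gamma$ with $C$ tends to infinity. We shall find an arc for which it is bounded.

Put an essential embedded arc $\gamma$ in minimal position with respect to the circles $\partial D_v$. Apart from its two ends, it meets the disks in disjoint chords, which we call \emph{passes}. Each pass has punctures on both sides. Now shrink the disks to the marked points and replace each arc of $\gamma\cap\Sigma$ by its geodesic representative. These representatives do not cross themselves or each other. Each is a concatenation of \emph{segments}, that is, straight arcs between marked points. It sweeps an angle between $\pi$ and $2\pi$ about any marked point that it touches on the way. If $e=1$, each representative is a single segment.

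Developing in $\wO$, we obtain a piecewise straight path between the two poles determined by $\gamma$. At a corner interior to an arc of $\gamma\cap\Sigma$, the two angles are $\theta$ and $\Theta-\theta$ with $\pi\le\theta\le2\pi$. Both are at least $\pi$.

Consider next a pass. Suppose that one side of it contains $\nu$ punctures and subtends an angle $\theta\in[0,2\pi]$ at the marked point. The chord differs from the boundary arc of that side by a loop around these $\nu$ punctures. So the angle between the two developed segments is $\theta+\sigma\nu J$ modulo $\Theta$. The two angles at this corner are therefore
\begin{equation}\label{eq: angles}
\nu J+\sigma\theta\qquad\text{and}\qquad(l-\nu)J+\sigma(2\pi-\theta).
\end{equation}
Indeed, these numbers are positive and their sum is $\Theta$.

\medskip\noindent{\bf Case 1.} \emph{$\sigma=1$ or $j\ge3p/2$.}

Both angles in \eqref{eq: angles} are at least $\pi$. So the developed path is a geodesic, and $\ell(\gamma)$ is the total length of its segments. A bound on this length bounds the intersection number with $C$. Applying this to the arcs $\varphi^i\gamma$ gives the desired contradiction.

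\medskip\noindent{\bf Case 2.} \emph{$\sigma=-1$ and $j<3p/2$.}

By \eqref{eq: hyp}, $p=6$, $e=1$, $l=m$ and $J\ge7\pi/3$. There is one disk $D$, and every corner comes from a pass. We claim that an arc with $\ell(\gamma)=0$ has no segments, and so lies in $D$. This will finish the proof. Indeed, an arc in $D$ joining two punctures has $\ell=0$, so all its images under powers of $\varphi$ can be isotoped into $D$ and off $C$.

Call a pass \emph{sharp} if one of its angles \eqref{eq: angles} is less than $\pi$. This angle is at least $J-2\pi\ge\pi/3$. It comes from a side with exactly one puncture, subtending more than $4\pi/3$. The other side, which we call the \emph{narrow} side, contains $m-1$ punctures and subtends a sector $I$ of angle less than $2\pi/3$.

Let $b$ be a sharp pass and let $b'$ be a pass adjacent to it along $\gamma$. The two ends of a segment point in opposite directions at the marked point. So $b'$ has an end in the sector $I+\pi$, and lies outside the narrow side of $b$. The side of $b'$ away from $b$ therefore contains exactly one puncture and subtends an angle at most $\pi$. By \eqref{eq: angles}, both angles of $b'$ are at least $4\pi/3$.

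Suppose that both neighbours of $b'$ are sharp. Their narrow sides are not disjoint, because $2(m-1)>m$. Their other sides are not disjoint, because each subtends more than $\pi$. So the narrow sides are nested; let $I$ be the larger sector. Both ends of $b'$ lie in $I+\pi$, and the side of $b'$ with one puncture subtends less than $2\pi/3$. Hence both angles of $b'$ exceed $5\pi/3$.

Now suppose that $\ell(\gamma)=0$ and that $\gamma$ has a segment. The developed path is closed and does not backtrack, so some subpath is a simple closed polygon. Its corners are a run of consecutive passes and one closing corner. The polygon bounds a non-positively curved disk. By the Gauss--Bonnet theorem, the sum over its corners of $\pi$ minus the interior angle is at least $2\pi$.

The closing corner contributes at most $\pi$, and a sharp pass contributes at most $2\pi/3$. Any other pass contributes at most $-\pi/3$ times the number of its sharp neighbours. So the contribution of each sharp pass is cancelled by those of its two neighbours, except that one neighbour may be missing at each end of the run. The sum is thus at most $\pi+2\pi/3<2\pi$. This contradiction proves the claim, and with it Proposition \ref{prop: rigid}. \qed

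\section{The case that $|T|\le1$ and $k$ does not divide $N$}\label{sec: last}

We return to the setting of \S\ref{sec: periodic}. By Proposition \ref{prop: divides}, $k\nmid N$. In particular $n\ne k$, so
\begin{equation}\label{eq: sizes}
n>k,\qquad N>3k,\qquad N>2(m+k).
\end{equation}
Using Lemma \ref{lem: invariants}, replace some of $h,f_1,f_2,f_3$ by their inverses so that $d=k$ and $d_i=e_i$. This changes only $g_0$ and $\epsilon$ in Proposition \ref{prop: torsion}. The relations of \eqref{eq: presentation} now read $f_i^{a_i}=h^{\sigma_i}$, with $\sigma_i=\pm1$, and
\begin{equation}\label{eq: ae}
a_ie_i\equiv\sigma_ik\pmod N.
\end{equation}
Call the index $i$ \emph{flat} if $a_i=p_i$; then $\sigma_i=1$. If $i$ is not flat, then $a_ie_i\ge N-k$. It follows that $a_i>2p_i$ and $a_i>m$.

\subsection{The homotopy class of the core}

\begin{lemma}\label{lem: divides}
Let $\psi:G\to GL_s(\C)$ be irreducible and non-trivial on $H$, with $s\le2$. Then $\prod_i\det(1-t^{e_i}\psi(f_i))$ divides $\det(1-t^m\psi(K))\det(1-t^k\psi(h))$ in $\C[t]$.
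\end{lemma}

\begin{proof}
By \eqref{eq: abelian} and \eqref{eq: flat}, $\epsilon\zeta^{\bar u(g_0)}=1$ for $\zeta=e^{2\pi i/N}$ and for its square. So $\epsilon=1$ and $\bar u(g_0)=0$. Proposition \ref{prop: torsion}, applied to $\psi\otimes\zeta^{\bar u}$, now shows that
\[
\tau_\psi(t)\prod_i\det(1-t^{e_i}\psi(f_i))=\det\psi(g_0)\det(1-t^m\psi(K))\det(1-t^k\psi(h))
\]
whenever $t^N=1$. Both sides are polynomials of degree $s(m+k)$, which is less than $N$ by \eqref{eq: sizes}. So they are equal.
\end{proof}

The \emph{ratio} of an element of $PSL_2(\C)$ is the quotient of its eigenvalues. It is defined up to inversion.

\begin{lemma}\label{lem: ratio}
Suppose that $i$ is not flat. Let $\rho:\Gamma\to PSL_2(\C)$ be a representation for which the ratio $\omega$ of $\rho(f_i)$ has order $a_i$. Then $e_i$ divides $m$, and $\rho(K)$ has ratio $\omega^{m/e_i}$.
\end{lemma}

\begin{proof}
Write $p=p_i$ and $e=e_i$. Then $\omega^p\ne\pm1$ and $\omega^m\ne1$.

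Suppose that $\rho$ is irreducible. Since $b_1(M(\alpha))=0$, we have $H^2(G;\C^*)=0$. So $\rho$ lifts to $\psi:G\to GL_2(\C)$, which is non-trivial on $H$ because it is non-abelian. Let $\eta$ be the scalar $\psi(h)$, and let $\mu,\mu'$ be the eigenvalues of $\psi(f_i)$, with $\mu/\mu'=\omega$.

We can arrange that neither $\mu^p/\eta$ nor $\mu'^p/\eta$ is $1$. Indeed, tensoring $\psi$ with $\det\psi$ multiplies each of these numbers by their product. If they are $1$ and $\omega^{\mp p}$, they become $\omega^{\mp p}$ and $\omega^{\mp2p}$.

Let $t^e=1/\mu$ and $t'^e=1/\mu'$. Neither $t$ nor $t'$ is then a root of $1-\eta X^k$. By Lemma \ref{lem: divides}, $t^{-m}$ and $t'^{-m}$ are eigenvalues of $\psi(K)$. They are distinct, since $\omega^m\ne1$. This holds for all choices of $t$ and $t'$, so $t^m$ does not depend on the choice of $t$. Hence $e\mid m$, and the eigenvalues of $\psi(K)$ are $\mu^{m/e}$ and $\mu'^{m/e}$.

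If $\rho$ is reducible, its ratios are given by a character $\psi$ of $G$ with $\psi(h)=1$ and $\psi(f_i)=\omega$. This character does not factor through $\bar u$, because $\bar u(f_i^p)=\bar u(h)$ and $\omega^p\ne1$. Lemma \ref{lem: divides} shows that $t^{-m}=\psi(K)$ whenever $t^e=1/\omega$. The conclusion follows as before.
\end{proof}

\begin{lemma}\label{lem: core}
At most one index is not flat. If $i$ is not flat, then $e_i\mid m$, and $K$ is conjugate to $f_i^{\pm m/e_i}$ in $\Gamma$.
\end{lemma}

\begin{proof}
Let $i$ be an index which is not flat. Then $S^2(a_1,a_2,a_3)$ is hyperbolic. Apply Lemma \ref{lem: ratio} to its Fuchsian representation $\rho_0$. We find that $l=m/e_i$ is an integer, and that $\rho_0(K)$ is elliptic of order $o=a_i/\gcd(a_i,l)>1$. So $K$ is conjugate in $\Gamma$ to a power of some $x_{i_0}$. It suffices to show that $i=i_0$. For then $i$ is unique, and comparing ratios under $\rho_0$ identifies the power.

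We first check that $o\ge5$ and $o\ne6$. By \eqref{eq: ae}, $\gcd(a_i,l)$ divides $p_i$. It is not $p_i$, since $k\nmid m$. Hence $o\ge2a_ie_i/k$. If $o\le6$, then $N-k\le a_ie_i\le3k$. This forces $k=6$, $n=7$, $m=3$ and $a_ie_i=15$, and then $o=5$. In every case there are at least four primitive $o$th roots of unity.

Suppose that $i\ne i_0$. Any three numbers are the traces of two matrices in $SL_2(\C)$ and their product. So there are representations of $\Gamma$ in which $x_{i_0}$ has the same ratio as under $\rho_0$, while the ratio of $f_i$ is an arbitrary primitive $a_i$th root of unity. The ratio of $K$ is the same in all of them. But by Lemma \ref{lem: ratio} it runs through all the primitive $o$th roots of unity, up to inversion. This is a contradiction.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm: precise}}
Order the indices so that $2$ and $3$ are flat and $p_2\le p_3$. If all three are flat, arrange also that $e_1=1$. Write $a,p,e,\sigma$ for $a_1,p_1,e_1,\sigma_1$. By Lemma \ref{lem: core}, $l=m/e$ is an integer. The condition $k\nmid N$ says that $p\nmid nl$.

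Applying $\bar u$ to the last relation of \eqref{eq: presentation} gives $c_1e+c_2e_2+c_3e_3\equiv0\pmod N$. So $c_2e_2+c_3e_3=ec'$ for an integer $c'$, and
\begin{equation}\label{eq: c1}
c_1\equiv-c'\pmod{nl}.
\end{equation}
Next we compute the order of $H_1(M(\alpha))$ in two ways. The torsion subgroup of $H_1(M)$ has order $m(2-T)$, so this order is $nm^2(2-T)$. By the presentation of $G$, it is also $a\,p_2p_3\,|\sigma c_1/a+c'/p|$. Since $2-T=k/(e_1e_2e_3)$, we obtain
\begin{equation}\label{eq: order}
|\sigma pc_1+ac'|=nl^2.
\end{equation}

We claim that $c'\equiv\pm1\pmod p$. If $p$ is $2$ or $3$, this follows from \eqref{eq: order}, because $p\nmid nl$. If $p=4$ then $c'=2c_2+c_3$, and if $p=6$ then $c'=3c_2+2c_3$. In these two cases it follows from $\gcd(c_i,p_i)=1$ for $i=2,3$.

Replacing $(c_1,c_2)$ by $(c_1-\sigma a,\,c_2+p_2)$ leaves the presentation of $\Gamma$ unchanged and adds $p$ to $c'$. Also, changing the signs of $c_1$ and $c'$ preserves \eqref{eq: c1} and \eqref{eq: order}. So we may assume that $c'=-1$, where now $f_1^{c_1}$ maps to $x^{\pm1}$ in $\Gamma$ and $x=x_2x_3$.

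Write $c_1=1+nlr$. Then \eqref{eq: order} becomes
\[
a=\sigma p+nl\kappa,\qquad\text{where }\kappa=\sigma pr\pm l.
\]
Since $p\nmid l$, we have $\kappa\ne0$. So the index $1$ is not flat. Since $nl>p$, we have $\kappa>0$. Moreover
\[
c_1\kappa=\kappa+r(a-\sigma p)\equiv\pm l\pmod a,
\]
so $x^\kappa=f_1^{\pm l}$ in $\Gamma$. By Lemmas \ref{lem: core} and \ref{lem: prong}, the image of $\beta$ in $\Gamma$ is conjugate to $x^{\pm j}$, where $j=n\kappa$.

We have $a=lj+\sigma p$, $j\ge6$ and $j>k$. If $j\le2k$, then $\kappa=1$, so $lj=nl$ is not divisible by $p$. Thus \eqref{eq: hyp} holds. Let $\rho$ be the composition $\pi_1(F)\to\pi_1(M)\to\Gamma$. The boundary components of $F$ are like-oriented on $\partial M$. So, for one orientation of $F$, $\rho$ sends each of them to a conjugate of $x^j$. The monodromy acts on $\pi_1(F)$ by conjugation in $\pi_1(M)$, so $\rho\circ\varphi_*$ is conjugate to $\rho$. As $\varphi$ is pseudo-Anosov, this contradicts Proposition \ref{prop: rigid}.

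Hence $n\le5$. This proves Theorem \ref{thm: precise}(3), and completes the proof of Theorem \ref{thm: conj}. \qed

\begin{thebibliography}{BGZ4}

\bibitem[Ag]{Ag} I. Agol, \emph{Bounds on exceptional Dehn filling II}, Geom. Topol. 14 (2010), 1921--1940.

\bibitem[BT]{BT} K. L. Baker and S. A. Taylor, \emph{Dehn filling and the Thurston norm}, J. Differential Geom. 112 (2019); arXiv:1608.02443.

\bibitem[BF]{BF} T. Barbot and S. Fenley, \emph{Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. 17 (2013), 1877--1954.

\bibitem[BGZ1]{BGZ1} S. Boyer, C. McA. Gordon and X. Zhang, \emph{Dehn fillings of large hyperbolic $3$-manifolds}, J. Differential Geom. 58 (2001), 263--308.

\bibitem[BGZ2]{BGZ2} S. Boyer, C. McA. Gordon and X. Zhang, \emph{Characteristic submanifold theory and toroidal Dehn filling}, Adv. Math. 230 (2012); arXiv:1104.3321.

\bibitem[BGZ3]{BGZ3} S. Boyer, C. McA. Gordon and X. Zhang, \emph{Dehn fillings of knot manifolds containing essential once-punctured tori}, Trans. Amer. Math. Soc. 366 (2014); arXiv:1109.5151.

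\bibitem[BGZ4]{BGZ4} S. Boyer, C. McA. Gordon and X. Zhang, \emph{Dehn fillings of knot manifolds containing essential twice-punctured tori}, Mem. Amer. Math. Soc. (2024); arXiv:2004.04219. Numbering refers to the arXiv version.

\bibitem[DH]{DH} A. J. Duncan and J. Howie, \emph{The genus problem for one-relator products of locally indicable groups}, Math. Z. 208 (1991), 225--237.

\bibitem[Fr]{Fr} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983), 299--303.

\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of $3$-manifolds II}, J. Differential Geom. 26 (1987), 461--478.

\bibitem[Go1]{Go1} C. McA. Gordon, \emph{Boundary slopes of punctured tori in $3$-manifolds}, Trans. Amer. Math. Soc. 350 (1998), 1713--1790.

\bibitem[Go2]{Go2} C. McA. Gordon, \emph{Dehn filling: a survey}, in Knot theory (Warsaw, 1995), Banach Center Publ. 42 (1998), 129--144.

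\bibitem[Ka]{Ka} T. Kadokami, \emph{Reidemeister torsion of Seifert fibered homology lens spaces and Dehn surgery}, Algebr. Geom. Topol. 7 (2007), 1509--1529.

\bibitem[La]{La} M. Lackenby, \emph{Surfaces, surgery and unknotting operations}, Math. Ann. 308 (1997), 615--632.

\bibitem[LM]{LM} M. Lackenby and R. Meyerhoff, \emph{The maximal number of exceptional Dehn surgeries}, Invent. Math. 191 (2013), 341--382.

\bibitem[Mi]{Mi} J. Milnor, \emph{Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968, 115--133.

\bibitem[Ni]{Ni} Y. Ni, \emph{Exceptional surgeries on hyperbolic fibered knots}, arXiv preprint, 2020.

\bibitem[Oh]{Oh} S. Oh, \emph{Reducible and toroidal $3$-manifolds obtained by Dehn fillings}, Topology Appl. 75 (1997), 93--104.

\bibitem[Sc]{Sc} M. Scharlemann, \emph{Sutured manifolds and generalized Thurston norms}, J. Differential Geom. 29 (1989), 557--614.

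\bibitem[Ta]{Ta} S. A. Taylor, \emph{Band-taut sutured manifolds}, Algebr. Geom. Topol. 14 (2014); arXiv:1109.5220.

\bibitem[Th]{Th} W. P. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.

\bibitem[Tu]{Tu} V. Turaev, \emph{Introduction to combinatorial torsions}, Birkh\"auser, 2001.

\bibitem[Wu]{Wu} Y.-Q. Wu, \emph{Dehn fillings producing reducible manifolds and toroidal manifolds}, Topology 37 (1998), 95--108.

\end{thebibliography}

\end{document}
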